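\documentclass[12pt]{amsart}
\usepackage{amscd,amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\W}{{\mathbb W}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\Prism}{\widehat{\mathbf{\Delta}}}
\newcommand{\mot}{{\rm mot}}
\DeclareMathOperator{\TCH}{TCH}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator*{\colim}{colim}

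\begin{document}
\title[Additive higher Chow groups and THH]{Additive higher Chow groups and topological Hochschild homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the additive cycle complexes of a smooth algebra $R$ over a Dedekind domain or a field are, integrally and for each fixed modulus, the graded pieces of the motivic filtration on the truncated topological restriction homology of $R$. For the smallest modulus, this describes $\THH(R)$ by algebraic cycles. We use this to express the Nygaard truncations of absolute prismatic cohomology by cycles, and to obtain a pro-system of spectral sequences converging to the relative $K$-theory of truncated polynomial algebras.
\end{abstract}

\maketitle

\section{Introduction}

Bloch and Esnault \cite{BE1}, \cite{BE2} introduced additive cycles in order to describe the relative groups $K_n(R[t]/(t^{m+1}),(t))$ geometrically. The resulting additive higher Chow groups $\TCH^q(R,n;m)$ have been studied for algebras over a field, and they are best understood in the Milnor range $q=n$. There, R\"ulling \cite{Ru} identified the groups of a field with big de Rham-Witt forms. In the paper \cite{KP} from which we start, Krishna and Park showed that the additive higher Chow groups of a smooth affine scheme form a Witt-complex, and deduced descent for free actions of finite groups of order prime to the characteristic. They then extended R\"ulling's theorem to regular semi-local algebras \cite{KP2}, which describes crystalline cohomology by cycles. Gupta and Krishna \cite{GK1}, \cite{GK2} compared the Milnor range with relative $K$-theory as $m\to\infty$. Outside this range one has the Chern classes of Iwasa and Kai \cite{IK}, but we know of no general computation in the literature.

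In this paper we determine the whole additive cycle complex for every modulus, and we allow mixed characteristic. There the place of the de Rham-Witt complex is taken by topological restriction homology, and that of crystalline cohomology by prismatic cohomology. We show that both are computed by algebraic cycles.

Let $z^q(R|m,\bullet)$ be the cycle complex of $\Spec R[t]$ with modulus $\{t^m=0\}$, so that $\TCH^q(R,n;m)=H_{n-1}z^q(R|m+1,\bullet)$. Let $\TR^{[m]}(R)$ be the big topological restriction homology for the truncation set $\{1,\dots,m\}$. Its $\pi_0$ is $\W_m(R)$, and $\TR^{[1]}(R)=\THH(R)$. We write $\gr^i$ for the graded pieces of the integral form of the motivic filtration of Bhatt, Morrow and Scholze. These objects are recalled in \S\ref{sec:recall}. Our main result is the following.

\begin{thm}\label{thm:main}
Let $R$ be an essentially smooth algebra over a Dedekind domain or a field, and let $q,m\ge1$. Then there is an equivalence
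\[
z^q(R|m+1,\bullet)\xrightarrow{\ \simeq\ }\gr^{q-1}\TR^{[m]}(R),
\]
compatible with flat pull-backs, restriction and Verschiebung. In particular, there is a strongly convergent spectral sequence
\[
\TCH^q(R,n;m)\ \Longrightarrow\ \pi_{n-1}\TR^{[m]}(R).
\]
\end{thm}

The case $m=1$ extends the Bloch-Esnault description of K\"ahler forms to all of topological Hochschild homology. For instance, B\"okstedt's groups $\THH_{2i-1}(\Z)=\Z/i$ are groups of algebraic cycles.

\begin{thm}\label{thm:integers}
Let $\sO_K$ be the ring of integers of a number field, with different $\mathfrak D$. For $i\ge1$, we have
\[
\TCH^{i+1}(\sO_K,2i;1)\simeq\THH_{2i-1}(\sO_K)\simeq\mathfrak D^{-1}/i\sO_K,
\]
and $\TCH^{i+1}(\sO_K,n;1)=0$ for $n\ne2i$.
\end{thm}

Let $\Prism_R\{q\}$ be the Nygaard-completed absolute prismatic cohomology of $R$ at a prime $p$, with its Breuil-Kisin twist, and let $\sN^{\ge\bullet}$ be the Nygaard filtration. The next result is a mixed characteristic counterpart of the description of crystalline cohomology in \cite{KP2}.

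\begin{thm}\label{thm:prism}
Let $R$ be as in Theorem \ref{thm:main} and let $q\ge1$. Then $\sN^{q}\Prism_R[2q]\simeq z^{q+1}(R|2,\bullet)^\wedge_p$, and
\[
\big(\Prism_R\{q\}/\sN^{\ge q}\big)[2q-1]\simeq
\Big(\colim_{\nu}\ \frac{z^q(R|p^\nu,\bullet)}{z^q(R|p^\nu+1,\bullet)}\Big)^\wedge_p,
\]
where the transition maps are the pull-backs along $t\mapsto t^p$.
\end{thm}

We also obtain the expected relation with relative $K$-theory, and \'etale descent with no condition on the order of the group. Below, $H_\mot$ is the motivic cohomology of Elmanto-Morrow \cite{EM} and Bouis \cite{Bo1}.

\begin{thm}\label{thm:K}
Let $R$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item There is an isomorphism of pro-groups
\[
\{\TCH^q(R,n;m)\}_m\simeq\{H^{2q-n}_\mot(R[t]/(t^{m+1}),(t);\Z(q))\}_m.
\]
The abutments of the spectral sequences of Theorem \ref{thm:main} form the pro-group $\{K_n(R[t]/(t^{m+1}),(t))\}_m$.
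\item The complex $z^q(-|m+1,\bullet)$ satisfies descent on the category of \'etale $R$-algebras.
\item $\TCH^q(R,n;m)=0$ unless $q\le n\le2q-1$. Its rationalization is $(\Omega^{q-1}_{R\otimes\Q})^{\oplus m}$ for $n=q$, and is zero otherwise.
\end{enumerate}
\end{thm}

Pro-groups cannot be avoided in (1), by (3) and the non-vanishing of $K_3(\Q[t]/(t^2),(t))$. We use the modulus condition of \cite{BS} and \cite{KP} throughout; the regulators of \cite{Pa} concern a different condition.

The proof of Theorem \ref{thm:main} goes as follows. In \S\ref{sec:moving} we replace cycles by motivic cohomology with supports satisfying the modulus condition, in the spirit of Levine's homotopy coniveau tower \cite{Le2}. The argument combines Levine's localization technique \cite{Le1} with Kai's idea of moving by high powers of $t$ \cite{Kai}. In \S\ref{sec:resolution} we show that the motivic cohomology of $S[t]/(t^N)$, for $S$ local, is computed by Zariski localizations of degenerate simplices like those of \cite{BE1}. In \S\ref{sec:transfers} we construct correspondences that decrease the growth of a support along a cube. They are adapted from Voevodsky's correspondences on the affine line \cite{Vo}, which were used with modulus by Saito \cite{Sa}. These tools give a comparison of pro-systems over every cube in \S\ref{sec:pro}. In \S\ref{sec:fixed} we assemble the cubes to reach a fixed modulus, and prove the above theorems.

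\bigskip

\textbf{Conventions.} The base ring $k$ is a Dedekind domain or a field. An \emph{essentially smooth} ring is a localization of a smooth $k$-algebra, and $R,S$ always denote such rings. We work in the derived $\infty$-category of abelian groups, and replace diagrams by strict diagrams of complexes when convenient. We write $|X_\bullet|$ for the total complex of a simplicial complex, or of a cubical complex modulo degeneracies, and $\Tot$ for cosimplicial totalization. We let $L\Omega^j_A$ be the $j$-th derived exterior power of the cotangent complex of $A$ over $\Z$.

We let $\Delta^l=\Spec\Z[z_0,\dots,z_l]/(\sum z_i-1)$. A family of substitutions depending on a parameter $\lambda$ gives a \emph{prism homotopy} between its values at $\lambda=0$ and $\lambda=1$. This is the alternating sum over $j$ of the $j$-th degeneracy combined with the substitution $\lambda=\sum_{i>j}z_i$. From now on, $m\ge2$ is the multiplicity of the divisor, except in the notations $\TCH$ and $\TR^{[m]}$.

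\section{Recollection of cycles and cohomology theories}\label{sec:recall}

\subsection{Cycles with modulus}
We use the cube $\square^n=\A^n$ with coordinates $y_1,\dots,y_n$ and faces $y_i\in\{0,1\}$. An integral closed subscheme $Z\subset\Spec R[t]\times\square^n$ not contained in $\{t=0\}$ \emph{has modulus $m$} if $m\{t=0\}\le\sum_i\{y_i=\infty\}$ as Cartier divisors on the normalization of its closure in $\Spec R[t]\times(\P^1)^n$. Those of codimension $q$ which meet all faces properly generate a cubical abelian group. Its nondegenerate complex is $z^q(R|m,\bullet)$.

It will be useful to express such conditions by equations.

\begin{lem}\label{lem:val}
Let $A$ be a noetherian $S$-algebra, and let $I\subset A$ be the $S$-span of a set $\Gamma$ which is closed under products. A closed set $W\subset\Spec A$ lies in $V(h)$ for some $h\in1+I$ if and only if, for every valuation of a residue field of $W$ with $|S|\le1$, some $\gamma\in\Gamma$ has $|\gamma|\ge1$. It suffices to test the generic points of $W$.
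\end{lem}

\begin{proof}
Necessity is the ultrametric inequality. For the converse we may assume that $W$ is integral, because $1+I$ is closed under products. If no $h\in1+I$ vanishes on $W$, then $I$ maps onto a proper ideal of the image of $S+I$ in the function field of $W$. By Chevalley's extension theorem, some valuation has $|S|\le1$ and $|I|<1$.
\end{proof}

\begin{defn}\label{defn:I}
A \emph{box} is a product $P\subset\Q^n_{\ge0}$ of $n$ sets, each of which is a point or an interval $[0,c]$ with $c\in\Q$. For rational $N>0$, let $I_{N,l}(S,P)\subset S[t,y_1,\dots,y_n]\otimes\sO(\Delta^l)$ be the $S$-span of the monomials
\[
t^ay^bz^c\quad\text{with}\quad a\ge1,\quad b\in aP,\quad N(c_0+\dots+c_l)\le a.
\]
For $l=0$ this is independent of $N$, and we write $I(S,P)$. We omit $P$ when $n=0$. We let $P_m=[0,1/m]$.
\end{defn}

The modulus condition says that $|t|^m\prod_i\max(1,|y_i|)\ge1$ for every valuation of the function field of $Z$ with $|R|\le1$. By Lemma \ref{lem:val}, \emph{$Z$ has modulus $m$ if and only if $Z\subset V(h)$ for some $h\in1+I(R,P_m^n)$.}

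\subsection{Motivic cohomology}
Let $\Z(q)^\mot$ be the motivic complex of \cite{Bo1}. We put $E^q=\Z(q)^\mot[2q]$ and write $E^q_W(Y)$ for the version with supports. We often drop $q$. We use the following known facts.

\smallskip
\noindent(M1) The $E^q$ form a graded ring of finitary Nisnevich sheaves, and $K\otimes\Q\simeq\bigoplus_qE^q\otimes\Q$ naturally. There is a multiplicative map $\Z(q)^\mot\to\Z(q)^{\TC}$ whose fibre is a cdh sheaf. Its target is defined by the cartesian square
\begin{equation}\label{eqn:TC}
\begin{CD}
\Z(q)^{\TC}(A)@>>>\widehat{L\Omega}{}^{\ge q}_A\\
@VVV@VVV\\
\prod_p\Z_p(q)(A)@>>>\prod_p(\widehat{L\Omega}{}^{\ge q}_A)^\wedge_p,
\end{CD}
\end{equation}
where $\Z_p(q)(A)$ is the fibre of $\varphi-{\rm can}:\sN^{\ge q}\Prism_A\{q\}\to\Prism_A\{q\}$. See \cite{Bo1}.

\smallskip
\noindent(M2) On essentially smooth schemes, $E^q$ is the Zariski hypercohomology of Bloch's cycle complex \cite{BK}, and it is represented by an oriented motivic ring spectrum \cite{Sp}, \cite{BEM}. So it has homotopy invariance, the projective bundle formula and Gysin maps. If $W$ has codimension $\ge q$, then $E^q_W(Y)$ is the group of codimension $q$ cycles supported on $W$, placed in degree zero, with the usual pull-backs. For any closed $W$, this gives a cycle map from Bloch's complex of cycles supported over $W$,
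\[
z^q_W(Y,\bullet)\to|E^q_{W\times\Delta^\bullet}(Y\times\Delta^\bullet)|\simeq E^q_W(Y).
\]
It is an equivalence when $k$ is local. (Localization \cite{Le1} and purity reduce this to the case of a field, which is contained in \cite{Le2}.)

\smallskip
\noindent(M3) Let $S$ be local with fraction field $L$. Then $H^i_\mot(S,\Z(q))=0$ for $i>q$, and $H^q_\mot(S,\F_p(q))\to H^q_\mot(L,\F_p(q))$ is injective \cite[\S4]{Ge}. If $k=\Z$, every element of $K^M_q(L)$ that is unramified on $S$ is a sum of symbols of units of $S$ \cite[Theorem 1.1 and \S2.1]{Lu}.

\smallskip
\noindent(M4) On rings, $\tau^{\le q}\F_p(q)^\mot$ is left Kan extended from smooth $\Z$-algebras \cite[\S2.1]{Bo2}.

\smallskip
\noindent(M5) The functor $\F_p(q)^{\TC}=\Z_p(q)/p$ is left Kan extended from polynomial rings and lies in cohomological degrees $\le q+1$. Its relative term for a henselian pair lies in degrees $\le q$ \cite[Theorems 5.1, 5.2]{AMMN}. Thus its $H^{q+1}$ is rigid, so that $\tau^{\le q}\F_p(q)^{\TC}$ is left Kan extended from smooth $\Z$-algebras by \cite[Lemma 7.6]{EM}.

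\begin{defn}\label{defn:F}
For a box $P$, we put
\[
F_{N,l}(S,P)=\colim_{h\in1+I_{N,l}(S,P)}E^q_{V(h)}(\Spec S[t,y]\times\Delta^l)[1].
\]
Let $F_N(S,P)=|F_{N,\bullet}(S,P)|$ and $F(S,P)=F_{N,0}(S,P)$. The objects $F(R,P_m^n)$ form a cubical complex, and we let $C_m(R)=|F(R,P_m^\bullet)|$.
\end{defn}

By Lemma \ref{lem:val} and (M2), there is a cycle map
\begin{equation}\label{eqn:cl}
{\rm cl}:z^q(R|m,\bullet)[1]\to C_m(R).
\end{equation}

\subsection{Truncated topological cyclic homology}\label{sec:TR}
Let $A$ be a noetherian local complete intersection ring, graded by a lattice $L$. Then $\THH(A)$ is the direct sum of its components of weight $w\in L$, and the $p$-th Frobenius sends weight $w$ to weight $pw$ (see \cite[Appendix A]{AMMN}). The weights pass to $\sN^{\ge\bullet}\Prism_A\{q\}$, because the quasiregular semiperfectoid covers used in \cite{BMS} can be chosen $L[1/p]$-graded (see also \cite{AKN}).

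Let $L_d$ be the set of $d$-fold multiples of primitive vectors. A \emph{truncation set} is a set $\Sigma\subset L\setminus\{0\}$ which meets only finitely many $L_d$, and such that $dw\in\Sigma$ with $d\ge1$ implies $w\in\Sigma$. Put $\Sigma_d=\Sigma\cap L_d$. The part $\THH(A)_\Sigma$ of weights in $\Sigma$ is a cyclotomic quotient of $\THH(A)$. Replace each complex in \eqref{eqn:TC} by the corresponding quotient, take the pull-back, and shift by $2q$. We call the result $M^q_\Sigma(A)$. It is the $q$-th graded piece of the motivic filtration on $\TC(\THH(A)_\Sigma)$, and it receives a map from $E^q(A)$.

When $A$ is $\mathbb N$-graded, we write $M^q_N(A)$ in the case $\Sigma=\{1,\dots,N-1\}$, and $\bar E^q(A)=\cone(E^q(A_0)\to E^q(A))$. Unless said otherwise, the $\mathbb N$-grading is the degree in $t$.

\begin{prop}\label{prop:M}
Let $T_0=\Z$, and $T_e=\Z/e[-1]$ for $e\ge1$.
\begin{enumerate}
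\item $M^q_\Sigma(A)$ has a natural finite filtration with graded pieces
\[
(L\Omega^j_A)_{\Sigma_d}\otimes T_e\,[2q-1-j],\qquad d\ge1,\quad j,e\ge0,\quad j+e<q.
\]
In particular, its homology lies in degrees $[q,2q-1]$, and it is the direct sum of the $M^q_{\Sigma\cap\rho}(A)$ over the rays $\rho$ of $L$.
\item For a homogeneous unit $y$, multiplication by the symbol $\{y\}$ descends to $M^{q-1}_\Sigma(A)[1]\to M^q_\Sigma(A)$. On the pieces in $(1)$, it is multiplication by $dy/y$.
\item For $B=S[t]/(t^N)$, we have $M^q_N(S[t])\simeq M^q_N(B)$, and $\bar E^q(B)\simeq M^q_K(B)$ for $K\ge qN$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Filter first by $d$. Frobenius raises $d$, so on the $d$-th graded piece the term $\Z_p(q)$ of \eqref{eqn:TC} becomes the fibre of can, which is
\begin{equation}\label{eqn:grd}
\big(\Prism_A\{q\}/\sN^{\ge q}\big)_{\Sigma_d}[-1].
\end{equation}
Cartan's formula for Euler vector fields shows that $d$ kills $(\widehat{L\Omega}_A)_{\Sigma_d}$. This complex is therefore the product of its $p$-completions. So the pull-back is unchanged if we replace $\widehat{L\Omega}{}^{\ge q}$ by $L\Omega^{<q}[-1]$ in the right column. The Nygaard and Hodge filtrations now filter the pull-back, with pieces $\gr^i\THH(A)_{\Sigma_d}[-2i-1]$ for $0\le i<q$; see \cite{BMS} and \cite[\S6]{BL}. By \cite{Mo}, the Postnikov filtration of $\THH(\Z)$ induces a finite filtration of $\gr^i\THH(A)$ with pieces $L\Omega^j_A\otimes T_{i-j}[2i-j]$. This gives the filtration. The bounds hold since $L\Omega^j_A$ has homology in degrees $[0,j]$.

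(2) The image of $\{y\}$ in $\Z(1)^{\TC}$ is given by the prismatic logarithm of $y$ and by $dy/y$. It has weight zero, and the above filtrations are multiplicative.

(3) The first assertion follows from (1). A cdh sheaf is nil-invariant, so by (M1), $\bar E^q(B)$ is the part of $\Z(q)^{\TC}(B)[2q]$ of positive weight. The complex $L\Omega^j_B$ has weights $<(j+1)N$. Hence the Nygaard-complete and Hodge-complete complexes of $B$ are the products of their weight components, and $\bar E^q(B)=\lim_KM^q_K(B)$. By (1), this tower is constant for $K\ge qN$.
\end{proof}

We have $\THH(R[t])_r=\THH(R)\otimes(S^1/C_r)_+$ for $r\ge1$. Thus $\TC$ of the part of weights $1,\dots,m$ is the suspension of the equalizer of
\[
\prod_{r\le m}\THH(R)^{hC_r}\rightrightarrows\prod_{pr\le m}(\THH(R)^{tC_p})^{hC_r},
\]
and this equalizer is $\TR^{[m]}(R)$. This is the truncated form of Hesselholt's description of $\TR$ by curves \cite{He}, \cite{Mc}. The motivic filtration of $\TR^{[m]}(R)$ is the one so obtained:
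\begin{equation}\label{eqn:grTR}
\gr^{q-1}\TR^{[m]}(R)=M^q_{m+1}(R[t])[-1].
\end{equation}
It is complete, and its $i$-th step is $i$-connective.

For $m=1$, it is the usual filtration of $\THH(R)$. Indeed,
\[
\gr^i\THH(R[t])_1=\gr^i\THH(R)\,t\oplus\gr^{i-1}\THH(R)[1]\,dt,
\]
and in \eqref{eqn:grd} the differential $t\mapsto dt$ cancels all terms except $\gr^{q-1}\THH(R)\,t$.

\section{Moving lemma with supports}\label{sec:moving}

In this section, $k$ is local with infinite residue field. We prove:

\begin{thm}\label{thm:moving}
The cycle map \eqref{eqn:cl} is an equivalence.
\end{thm}

Both sides commute with filtered colimits of localizations, so we may assume that $R$ is smooth. The usual moving techniques do not preserve the modulus. We therefore apply them after adjoining a variable $\tau$, which will be replaced by a high power of $t$ only at the end.

\subsection{An auxiliary family of supports}
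Since $t$ is invertible on all our supports, we may work on $Y_n=\Spec R[t^{\pm1},y_1,\dots,y_n]$. Let $Y_n'=Y_n\times\Spec\Z[\tau^{\pm1}]$. For $h\in1+I(R,P^n_m)$, let $\Psi^h_l$ be the family of closed subsets of $Y_n'\times\Delta^l$ whose closure in $Y_n\times\A^1_\tau\times\Delta^l$ meets $\{\tau=0\}$ only inside $V(h)$. Equivalently, they lie in some $V(h^s+\tau Q)$, with $Q$ regular on $Y_n\times\A^1_\tau\times\Delta^l$. Put $\Psi_{n,l}=\bigcup_h\Psi^h_l$.

Let $D_{n,l}=E^q_{\Psi_{n,l}}(Y_n'\times\Delta^l)$. Let $Z'_{n,l}$ be the group of codimension $q$ cycles with support in $\Psi_{n,l}$ that meet the faces of $\Delta^l$ properly. Let $Z_{n,l}\subset Z'_{n,l}$ consist of those that meet all faces of $\square^n\times\Delta^l$ properly. Both $Z_{n,l}$ and $D_{n,l}$ are cubical in $n$ and simplicial in $l$.

We need Levine's localization theorem in the following form. Let $Y$ be smooth over $k$, and let $W\subset Y$ be closed with complement $U$. Let $\Psi_l$ be families of supports on $Y\times\Delta^l$ which contain $W\times\Delta^l$ and are stable under inverse images by ${\rm id}\times g$, for all $k$-morphisms $g:\Delta^{l'}\to\Delta^l$. Then
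\begin{equation}\label{eqn:Levine}
z^q_\Psi(Y,\bullet)/z^q_W(Y,\bullet)\to z^q_{\Psi|_U}(U,\bullet)
\end{equation}
is a quasi-isomorphism. Without $\Psi$ this is the localization theorem of \cite{Le1}. It is deduced from \cite[Theorem 1.9]{Le1}, in which the moved cycle and the homotopy are integral combinations of pull-backs by maps ${\rm id}\times g$. These preserve $\Psi$, so the same deduction gives \eqref{eqn:Levine}.

\begin{lem}\label{lem:mov1}
For each $n$, the cycle map $Z'_{n,\bullet}\to|D_{n,\bullet}|$ is an equivalence.
\end{lem}

\begin{proof}
It suffices to treat each family $\Psi^h$. Let $W=V(h)\times\G_m\subset Y_n'$ and $U=Y_n\setminus V(h)$. With supports in $W$, the cycle map is an equivalence by (M2). By \eqref{eqn:Levine} and the localization triangle for $E$, it remains to show that both sides are acyclic over $U\times\G_m$.

There, $\Psi^h_l$ consists of the closed subsets of $U\times\A^1_\tau\times\Delta^l$ that miss $\{\tau=0\}$. By excision we may work on $U\times\A^1_\tau$. The substitution $\tau\mapsto\lambda\tau$ preserves this family. It also preserves proper intersection with faces, because the inverse images lie in $\{\lambda\ne0\}$, where it is an automorphism. Its prism homotopy contracts both complexes.
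\end{proof}

\begin{lem}\label{lem:mov2}
For each $n$, the inclusion $Z_{n,\bullet}\subset Z'_{n,\bullet}$ is a quasi-isomorphism.
\end{lem}

\begin{proof}
For $g\in k^n$, the substitution $y\mapsto y+\lambda\tau g$ is an automorphism which is the identity modulo $\tau$. So its prism homotopy acts on $Z'_{n,\bullet}$. Given finitely many cycles, it suffices to choose $g$ so that their translates at $\lambda=1$ lie in $Z_{n,\bullet}$, and so that the homotopy keeps in $Z_{n,\bullet}$ those that were already there.

Let $Z$ be one of the cycles. Fix a face of $\square^n$ and a face $G$ of the simplex on which we test the pull-back of $Z$. Over $\{\lambda=0\}\subset G$ nothing is moved, so the codimension is correct there if $Z\in Z_{n,\bullet}$. Over $\{\lambda\ne0\}$, regard $g$ as a variable in $\A^n_k$. Since $\lambda\tau$ is invertible, the substitution is then a smooth map to $Y'_n\times G'$, where $G'$ is the face onto which $G$ maps. So the inverse image $\tilde Z$ of $Z$ has codimension $\ge q$.

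Over the fraction field of $k$, the fibre of $\tilde Z$ at a general $g$ has codimension $\ge q$. If $k$ is a discrete valuation ring, the special fibre of $\tilde Z$ has codimension $\ge q-1$ in the ambient special fibre. The same then holds for its fibre at $g$ when the reduction of $g$ is general, and this again means total codimension $\ge q$. As the residue field is infinite, some $g\in k^n$ satisfies all of these finitely many conditions.
\end{proof}

\subsection{Eliminating the auxiliary variable}

\begin{proof}[Proof of Theorem \ref{thm:moving}]
Pull-back to $Y'_n$ gives the horizontal maps in the commutative square
\[
\begin{CD}
z^q(R|m,\bullet)@>>>|Z_{\bullet,\bullet}|\\
@VVV@VV{\simeq}V\\
C_m(R)[-1]@>>>|D_{\bullet,\bullet}|,
\end{CD}
\]
whose right arrow is an equivalence by Lemmas \ref{lem:mov1} and \ref{lem:mov2}. We construct compatible retractions of the rows on large subcomplexes.

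Let $\Psi^{(N)}_{n,l}\subset\Psi_{n,l}$ be defined by those equations $h+\tau Q$ in which $\tau Q$ is a combination of monomials $t^a\tau^ey^bz^c$ with
\[
a+Ne\ge\max(1,mb_1,\dots,mb_n,m\textstyle\sum c_i).
\]
These families are stable under faces and degeneracies, and they increase to $\Psi_{n,l}$. Define $\kappa_l:\square^l\to\Delta^l$ by
\[
\kappa_l(x)=(1-x_1,\ x_1(1-x_2),\ \dots,\ x_1\cdots x_{l-1}(1-x_l),\ x_1\cdots x_l).
\]
For $g\in k^\times$, substitute $\tau=gt^N$ and $z=\kappa_l(y_{n+1},\dots,y_{n+l})$. As $\kappa_l$ is multilinear, this takes the equations of $\Psi^{(N)}_{n,l}$ into $1+I(R,P^{n+l}_m)$.

On the face $x_i=1$, the map $\kappa_l$ is $\kappa_{l-1}$ followed by the $(i-1)$-th coface. On $x_l=0$, it is $\kappa_{l-1}$ followed by the $l$-th coface. On the other faces it is degenerate. Thus, with the usual signs, pull-back defines a chain map $\sigma_{N,g}$ from the part of $|D_{\bullet,\bullet}|$ with supports in $\Psi^{(N)}$ to $C_m(R)[-1]$. It is a retraction of the bottom row.

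The map $\kappa_l$ preserves proper intersection with faces, because it maps the interior of each face of $\square^l$ smoothly to a face of $\Delta^l$. The divisors $\{\tau=gt^N\}$ are disjoint for units $g$ with distinct residues. So, given finitely many cycles in $Z_{\bullet,\bullet}$, we can choose $N$ and then $g$ so that this divisor contains no component of any of their faces. Then $\sigma_{N,g}$ takes these cycles to $z^q(R|m,\bullet)$, compatibly with the cycle maps.

Now let $\alpha$ be a homology class of $C_m(R)[-1]$. In $|D_{\bullet,\bullet}|$ it equals the class of a cycle $\xi$ of $|Z_{\bullet,\bullet}|$, and the equality already holds with supports in some $\Psi^{(N)}$. For suitable $g$, we get $\alpha={\rm cl}(\sigma_{N,g}\xi)$. If instead a cycle $\eta$ has ${\rm cl}(\eta)=0$, then $\eta=\partial\xi$ in $|Z_{\bullet,\bullet}|$, and $\eta=\partial\sigma_{N,g}\xi$ for suitable $N$ and $g$.
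\end{proof}

\section{Resolution theorem}\label{sec:resolution}

Let $k$ be arbitrary. For an integer $N\ge1$, let
\begin{equation}\label{eqn:A}
A_{N,l}=S\oplus I_{N,l}(S)=S[t,u_0,\dots,u_l]/(\textstyle\sum u_i-t^N),\qquad u_i=t^Nz_i.
\end{equation}
This is a polynomial ring over $S$. The simplicial ring $A_{N,\bullet}$ is the bar resolution of $S[t]/(t^N)$. Let $A^{\rm loc}_{N,l}$ be the localization at $1+I_{N,l}(S)$. It is local if $S$ is. The inverted elements are units in $S[t]/(t^N)$, so $A^{\rm loc}_{N,\bullet}$ is still a resolution. The aim of this section is the following result.

\begin{thm}\label{thm:res}
If $S$ is local, then $|E(A^{\rm loc}_{N,\bullet})|\to E(S[t]/(t^N))$ is an equivalence.
\end{thm}

The rings here are not henselian, so this does not follow formally from (M4). We fix a prime $p$ and write $H^i(-)=H^i_\mot(-,\F_p(q))$.

\begin{lem}\label{lem:symbols}
For every local ring $A$, the group $H^q(A)$ is generated by symbols of units.
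\end{lem}

\begin{proof}
By (M4), we may assume that $A$ is essentially smooth over $\Z$. By (M3), a class lifts to $H^q_\mot(A,\Z(q))$. Its restriction to the fraction field is unramified, so it is a sum of symbols of units of $A$. The injectivity in (M3) finishes the proof.
\end{proof}

\begin{lem}\label{lem:birel}
Let $I,J$ be ideals of a noetherian ring $A$ with $I\cap J=0$. The total fibre of $\F_p(q)^\mot$ on the square formed by $A$, $A/I$, $A/J$ and $A/(I+J)$ lies in cohomological degrees $\le q$.
\end{lem}

\begin{proof}
By (M1), we may use $\F_p(q)^{\TC}$ instead. On \'etale $A$-algebras, the total fibre is a finitary Nisnevich sheaf that vanishes away from $V(I+J)$. So we may henselize $A$ along $I+J$. Then the cohomology in degree $q+1$ is constant on the square, and we may pass to $\tau^{\le q}$.

By (M5), this functor is a colimit of functors $\Z[X(-)][-q]$ and their suspensions, with $X$ smooth and affine over $\Z$. The set $X(A)$ is the fibre product of $X(A/I)$ and $X(A/J)$ over $X(A/(I+J))$, and both of the maps involved are surjective by Hensel's lemma. Hence
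\[
\Z[X(A)]\to\Z[X(A/I)]\oplus\Z[X(A/J)]\to\Z[X(A/(I+J))]\to0
\]
is exact. So the total fibre of $\Z[X(-)]$ lies in degree zero, and the lemma follows.
\end{proof}

\begin{lem}\label{lem:union}
Let $Z$ be a noetherian local $k$-scheme which is a union of closed subsets $Z_1,\dots,Z_r$. Suppose that the $Z_i$ and all their intersections are essentially smooth with their reduced structures. Then $H^i(Z)=0$ for $i>q$.
\end{lem}

\begin{proof}
By (M1) and (M5), these groups are insensitive to nilpotents. So we may assume that $Z$ is reduced. The case $r=1$ is (M3). In general, put $Z'=Z_1\cup\dots\cup Z_{r-1}$. By induction, the lemma holds for $Z'$, $Z_r$ and $Z'\cap Z_r$. The map $H^q(Z_r)\to H^q(Z'\cap Z_r)$ is surjective by Lemma \ref{lem:symbols}. So the homotopy pull-back of the three motivic complexes lies in degrees $\le q$. Now apply Lemma \ref{lem:birel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:res}]
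Write $A_l=A^{\rm loc}_{N,l}$ and $B=S[t]/(t^N)$. The kernel $J_\bullet$ of $A_\bullet\to B$ is contractible. The surjection $GL(A_\bullet)\to GL(B)$ has kernel $1+M_\infty(J_\bullet)$, so it is a weak equivalence. All these rings have $K_0=\Z$ and no negative $K$-groups. The plus construction therefore gives $|K(A_\bullet)|\simeq K(B)$. By (M1), the theorem holds rationally.

It remains to work modulo $p$. By (M5), the statement holds for $\F_p(q)^{\TC}$. So it suffices to prove it for the cdh sheaf $\Phi$ which is the fibre of $\F_p(q)^\mot\to\F_p(q)^{\TC}$. Consider the $(l+1)$-cube of the quotients of $A_l$ by subsets of $\{u_0,\dots,u_l\}$. Its last vertex is $B$. Let $\Phi_l$ be the total fibre of $\Phi$ on this cube. As for any augmented simplicial object (see \cite[Lemma 1.2.4.17]{HA}), we have
\[
\cone\big(|\Phi(A_\bullet)|\to\Phi(B)\big)\simeq\colim_l\Phi_l[l+1].
\]
By descent for closed covers, $\Phi_l$ is the fibre of $\Phi(A_l)\to\Phi(A_l/(u_0\cdots u_l))$. Lemma \ref{lem:union} applies to both rings. Together with (M5), it shows that $\Phi_l$ lies in cohomological degrees $\le q+3$ for every $l$. So the colimit is zero.
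\end{proof}

\section{Transfers}\label{sec:transfers}

In this section, $k$ is arbitrary and homology may be taken with any coefficients. We prove two injectivity statements for the complexes $F_N$, and Zariski descent for the cycle complex.

\subsection{Traces and homotopies}
Let $U$ be essentially smooth and let $f\in\sO(U)[w]$ be monic. Let $O\subset\A^1_U$ be open and $W\subset O$ closed. Suppose that $W\cap V(f)$ is closed in $\A^1_U$, and that its image lies in a closed set $W'\subset U$. Multiplication by the divisor of $f$, excision and push-forward define
\[
\tr_f:E^q_W(O)\to E^{q+1}_{W\cap V(f)}(O)\simeq E^{q+1}_{W\cap V(f)}(\P^1_U)\to E^q_{W'}(U).
\]
This is natural in $O,W,W'$ and under base change in $U$. We have $\tr_{fg}=\tr_f+\tr_g$. When $O=\A^1_U$, the projection formula shows that $\tr_{w-s}$ is the pull-back along the section $s$. The divisor classes live in discrete complexes by (M2), so these identities hold as natural transformations on schemes over $U$. They therefore pass to total complexes over $\Delta^\bullet$.

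\begin{lem}\label{lem:homotopy}
Let $D\ge N(N+1)$. The two maps $F_{N+1}(S,P\times[0,1/D])\to F_N(S,P)$ that set the last variable $\lambda$ to $0$ and to $1$ are homotopic.
\end{lem}

\begin{proof}
Under the prism homotopy, a monomial of $t$-degree $a$ acquires $z$-degree at most $a/D+a/(N+1)\le a/N$.
\end{proof}

\subsection{The action of Witt vectors}
For $g\in1+tS[t]$, choose $d\ge\deg g$ and put $f=w^dg(1/w)$. Let $g\star$ be the pull-back along $t\mapsto tw$ followed by $\tr_f$. Since $w$ is integral over $S$ on $V(f)$, Lemma \ref{lem:val} shows that $g\star$ acts on $F_N(S,P)$. It does not depend on $d$, because the pulled back supports miss $\{w=0\}$. This is a special case of the Pontryagin product of \cite[\S5]{KP}. The operator $[a]=(1-at)\star$ is the pull-back along $t\mapsto at$, and
\begin{equation}\label{eqn:star}
(gg')\star=g\star{}+g'\star,\qquad g(at)\star=g\star\circ[a].
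\end{equation}
For the second identity, note that both sides produce supports on which $a$ is invertible. By excision they can be compared there, and they differ by the change of coordinate $w\mapsto aw$.

Suppose that $g_0\equiv g_1\bmod t^D$, and let $g_\lambda=(1-\lambda)g_0+\lambda g_1$. For every valuation with $|S|\le1$, the roots of $w^dg_\lambda(1/w)$ satisfy
\begin{equation}\label{eqn:roots}
|w|\le\max(1,|\lambda|)^{1/D}.
\end{equation}
So $g_\lambda\star$ maps $F_N(S,P)$ to $F_N(S,P\times[0,1/D])$.

\begin{lem}\label{lem:local}
If $\alpha\in H_iF_{N+1}(S,P)$ vanishes in $H_iF_{N+1}(S_{\mathfrak p},P)$ for all primes $\mathfrak p$, then it vanishes in $H_iF_N(S,P)$.
\end{lem}

\begin{proof}
Since $E$ is finitary, $\alpha$ vanishes over the rings $S[1/a_j]$ for finitely many $a_j$ that generate the unit ideal. Fix $a=a_j$. Any equation $h$ over $S[1/a]$ satisfies $h(a^st)\in1+aI_{N+1,l}(S,P)$ for large $s$. So $\alpha$ already vanishes in the complex formed with the equations that have this property for one large $s$. By excision, $[a^s]$ maps that complex to $F_{N+1}(S,P)$. Thus $[a^s]\alpha=0$.

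All powers of the $a_j$ generate the unit ideal. Correcting one coefficient at a time, we find $g_j\in1+tS[t]$ with $1-t\equiv\prod_jg_j(a_j^st)\bmod t^{N(N+1)}$. By \eqref{eqn:star}, \eqref{eqn:roots} and Lemma \ref{lem:homotopy}, we have $\alpha=\sum_jg_j\star[a_j^s]\alpha=0$ in $H_iF_N(S,P)$.
\end{proof}

\begin{lem}\label{lem:Zariski}
The complex $z^q(-|m,\bullet)$ satisfies descent for finite covers by principal open subsets of $\Spec R$. Its stalks are its values on the local rings.
\end{lem}

\begin{proof}
On cycles, $g\star$ is a flat pull-back to $V(f)\cap\{w\ne0\}$ followed by a finite flat push-forward from $V(f)$. So it preserves proper intersections and commutes with faces. By \eqref{eqn:roots} with $D=m$, and with $\lambda$ as a new cube coordinate, its effect on homology depends only on $g$ modulo $t^m$. Composing two such operators multiplies the roots $w$. Hence $H_iz^q(R|m,\bullet)$ is a $\W_{m-1}(R)$-module.

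The operator $[a]$ kills the cycles supported on $V(a)$. A high power of it turns a cycle over $R[1/a]$ into a cycle over $R$ which is disjoint from $V(a)$. So the homology over $R[1/a]$ is the localization of the homology over $R$ at $[a]$. If the $a_j$ generate the unit ideal of $R$, then the $[a_j]$ generate that of $\W_{m-1}(R)$. The augmented \v Cech complexes of the homology groups are therefore exact. The assertion on stalks follows by spreading out cycles and their equations.
\end{proof}

\subsection{Decreasing the growth of supports}

\begin{prop}\label{prop:growth}
Let $P$ be a box, and let $y$ be the variable of the last factor of $P\times P_m$. Suppose that $\alpha\in H_iF_{N+1}(S,P\times P_m)$ vanishes in $H_iF_{N+1}(S[y],P)$. Then its image in $H_iF_N(S,P\times P_m)$ comes from $H_iF_N(S,P\times\{1/m\})$.
\end{prop}

\begin{proof}
Write $F(J)=F_{N+1}(S,P\times J)$, and let $y'$ denote the variables of $P$. As $F_{N+1}(S[y],P)=\colim_KF([0,K])$, the class $\alpha$ vanishes in $F([0,K])$ for some integer $K\ge1$.

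\textbf{Step 1.} Put $v=t^my$. For $J=P_m$ or $J=\{1/m\}$, the equations of the supports are polynomials in $t,v,y',z$. In the second case they do not involve $t$. Let $F^+(J)$ be the complex defined by the same equations on $\Spec S[t,v,y']\times\Delta^\bullet$. Inverting $t$ gives a map $F^+(J)\to F(J)$.

The fibre $Q$ of this map is the cohomology with supports in the sets $V(t,h)$. These sets are the same for both choices of $J$. The map $Q\to F^+(\{1/m\})$ is null, because restriction to $t=1$ is an equivalence on the target and kills the source. So $F(\{1/m\})\to Q[1]$ is surjective on homology. We can therefore write $\alpha=\alpha_0+\beta$, where $\alpha_0$ comes from $F^+(P_m)$ and $\beta$ comes from $F(\{1/m\})$.

\textbf{Step 2.} Choose an integer $e>K$ with $D:=me\ge N(N+1)$, and put
\[
f_\lambda=w^{D-1}(w-t)+\lambda v^e.
\]
Let $\mu$ be the substitution $(t,v)\mapsto(w,v)$. For a valuation with $|S|\le1$, put $\theta=\max(|t|,|v|^{1/m})$. On $V(f_\lambda)$ we have
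\begin{equation}\label{eqn:theta}
|w|\le\theta\max(1,|\lambda|)^{1/D}.
\end{equation}
We claim that $c=\tr_{f_1}\circ\mu^*$, formed with $O=\{w\ne0\}$, maps $F([0,K])$ to $F^+(P_m)$.

Each monomial $t^ay^b$ with $b\le aK$ is a product of $a$ monomials $ty^j$ with $0\le j\le K$. On $V(f_1)\cap O$, the function $\xi_j=\mu(ty^j)=w(v/w^m)^j$ satisfies
\[
\xi_j^{\,e}=w^{e-j}(t-w)^j.
\]
Let $h$ be one of the equations for $F([0,K])$, and let $W$ be the closure of $V(\mu h)\cap V(f_1)\cap O$ in $V(f_1)$. The $\xi_j$ generate a finite extension of $\sO(W)$. They lie in the radical of $(w)$ there, because $j<e$. So the equation $\mu h=0$ shows that $w$ is a unit on $W$. Thus $W\subset O$, and the trace is defined.

By \eqref{eqn:theta}, we also have $|\xi_j|\le\theta$. At each valuation on $W$, some monomial of $\mu h-1$ has absolute value $\ge1$. If it comes from $t^ay^b\gamma$, with $\gamma$ a monomial in $y',z$, then $\theta^a|\gamma|\ge1$. So one of $t^{am}\gamma^m$ and $v^a\gamma^m$ has absolute value $\ge1$. The claim now follows from Lemma \ref{lem:val}.

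\textbf{Step 3.} We have $c(\alpha_0)+c(\beta)=c(\alpha)=0$. Since $\mu$ fixes $v$, the class $c(\beta)$ comes from $F^+(\{1/m\})$.

On $F^+(P_m)$ we may use $O=\A^1$. By \eqref{eqn:theta} and Lemma \ref{lem:val}, $\tr_{f_\lambda}\circ\mu^*$ maps $F^+(P_m)$ to the analogous complex with an additional factor $[0,1/D]$ for $\lambda$. Lemma \ref{lem:homotopy} holds for $F^+$ with the same proof. So, after passing from $N+1$ to $N$,
\[
c(\alpha_0)=\tr_{f_0}\mu^*\alpha_0=\alpha_0+(D-1)\,\alpha_0|_{t=0}.
\]
The last term is obtained by the substitution $t\mapsto0$, so it comes from $F^+(\{1/m\})$. Hence so does $\alpha_0$, and the proposition follows.
\end{proof}

\section{Comparison of pro-systems}\label{sec:pro}

In this section, $k$ is arbitrary and all homology has coefficients in a fixed prime field $\Lambda$.

\subsection{The comparison map}
Let $N$ be an integer and $N'>N$. Every $h\in1+I_{N',l}(S)$ lies in $1+tA_{N,l}$, with $A_{N,l}$ as in \eqref{eqn:A}. Since $A_{N,l}[1/t]=S[t^{\pm1}]\otimes\sO(\Delta^l)$, excision and homotopy invariance give
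\begin{equation}\label{eqn:exc}
E_{V(h)}(\Spec S[t]\times\Delta^l)[1]\simeq\cone\big(E(S)\to E(A_{N,l}[1/h])\big).
\end{equation}
Using the augmentations $A_{N,l}[1/h]\to S[t]/(t^N)$, we obtain
\[
\psi_N:F_{N'}(S)\to\bar E(S[t]/(t^N))\to M_N(S[t]/(t^N))\simeq M_N(S[t]).
\]
We take $N'=N+1$ unless said otherwise. The maps $\psi_N$ form a map of towers. They are natural for homomorphisms $S[t]\to S'[t]$ that take $S$ to $S'$ and $t$ to an $S'$-multiple of $t$. For a box $P$, we also write $\psi_N$ for the composite
\[
F_{N+1}(S,P)\to F_{N+1}(S[y])\to M_N(S[t,y]).
\]

Grade $S[t,y]$ by $\Z^{1+n}$. By Proposition \ref{prop:M}(1), $M_N(S[t,y])$ is the direct sum of components indexed by the rays through $(1,u)$, for $u\in\Q^n_{\ge0}$. Let $M_N(S,P)$ be the sum of those with $u\in P$. Only finitely many of them are nonzero.

\begin{lem}\label{lem:weights}
The image of $H_iF_{N+1}(S,P)$ under $\psi_N$ lies in $H_iM_N(S,P)$.
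\end{lem}

\begin{proof}
Let $u\notin P$. Choose an integral linear form $\ell=(\ell_0,\dots,\ell_n)$ which is positive on $\{1\}\times P$ and negative at $(1,u)$. Let $\vartheta$ be the substitution $t\mapsto x^{\ell_0}t$, $y_j\mapsto x^{\ell_j}y_j$. It takes $I_{N+1,l}(S,P)$ into $xI_{N+1,l}(S[x,y])$. By excision, for every class $\alpha$, the class $\vartheta\alpha$ of $F_{N+1}(S[x^{\pm1},y])$ extends to $F_{N+1}(S[x,y])$.

Hence $\vartheta\psi_N\alpha$ has no component of negative degree in $x$. But $\vartheta$ preserves the decompositions into rays, it is split by $x\mapsto1$, and it takes the ray of $u$ to a ray of negative $x$-degree. So the $u$-component of $\psi_N\alpha$ is zero.
\end{proof}

\begin{thm}\label{thm:pro}
Let $S$ be local. For all $i$ and $n$, the map
\[
\psi:\{H_iF_{N+1}(S,P^n_m)\}_N\to\{H_iM_N(S,P^n_m)\}_N
\]
is an isomorphism of pro-groups.
\end{thm}

\subsection{Boxes consisting of one point}

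\begin{lem}\label{lem:point}
Let $P=\{u\}$ and let $S$ be local. Then $\psi:\{H_iF_{N+1}(S,P)\}_N\to\{H_iM_N(S,P)\}_N$ is a pro-isomorphism. The indices at which its kernel and cokernel die can be chosen independently of $S$.
\end{lem}

\begin{proof}
\textbf{Step 1.} Suppose that $n=0$. Let $\tilde F_N=\cone(E(S)\to|E(A^{\rm loc}_{N,\bullet})|)$. By Theorem \ref{thm:res}, it is equivalent to $\bar E(S[t]/(t^N))$. The equivalences \eqref{eqn:exc} give a map $F_{N+1}(S)\to\tilde F_N$. The inclusions $A_{N,l}\subset S[t]\otimes\sO(\Delta^l)$ give a map $\tilde F_N\to F_N(S)$. The composites of these maps in either order are transition maps. By Proposition \ref{prop:M}(3), the same is true of the maps
\[
M_{qN}(S[t])\to\bar E(S[t]/(t^N))\to M_N(S[t]).
\]
This proves the case $n=0$. For $q\le0$, both sides are zero.

\textbf{Step 2.} In general, a variable $y_j$ with $u_j=0$ may be dropped on both sides, by homotopy invariance and Proposition \ref{prop:M}(1). So assume that all $u_j>0$. Put $y_0=t$, let $b=(b_0,\dots,b_n)$ be the primitive vector on the ray of $(1,u)$, and put $v=y_0^{b_0}\cdots y_n^{b_n}$. We may restrict to the indices $N=b_0N_0$. The equations defining $F_{N+1}(S,P)$ are then exactly those defining $F_{N_0+1/b_0}(S)$, written in the variable $v$. Also $M_N(S,P)=M_\Sigma(S[t,y])$ for $\Sigma=\{b,2b,\dots,(N_0-1)b\}$.

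Choose $s$ such that $b_s$ is invertible in $\Lambda$. Then $v$ and the $y_j$ with $j\ne s$ form a $\Lambda$-basis of the character group of the torus $\G_m^{1+n}$. The supports lie in this torus, and $v:\G_m^{1+n}\to\G_m$ is a trivial $\G_m^n$-bundle. The formula for the motivic cohomology of a product with a split torus shows that multiplication by the symbols $\{y_J\}$ gives an isomorphism
\begin{equation}\label{eqn:torusF}
\bigoplus_{J\not\ni s}H_{i-|J|}F^{q-|J|}_{N_0+1/b_0}(S)\xrightarrow{\simeq}H_iF^q_{N+1}(S,P),
\end{equation}
where $J$ runs over subsets of $\{0,\dots,n\}$.

Let $S'=S[y_j^{\pm1}:j\ne s]$. For $d\ge1$, the forms of weight $db$ on $\Z[t,y]$ are $v^d$ times the exterior algebra on the $dy_j/y_j$. They do not change when some of the variables are inverted. By Proposition \ref{prop:M}(1) and (2), we get $M_\Sigma(S[t,y])\simeq M_\Sigma(S'[y_s])$, and multiplication by the same symbols gives
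\begin{equation}\label{eqn:torusM}
\bigoplus_{J\not\ni s}H_{i-|J|}M^{q-|J|}_{N_0}(S[v])\xrightarrow{\simeq}H_iM^q_\Sigma(S'[y_s]).
\end{equation}

It remains to see that $\psi$ matches \eqref{eqn:torusF} with \eqref{eqn:torusM}. The equations $h$ lie in $1+vA_l$ for the polynomial ring $A_l=S[t,y][v^{N_0}z_0,\dots,v^{N_0}z_l]$. This is a subring of the ring used to define $\psi_N$, and the two agree after inverting $v$. So we may use $A_l$ in \eqref{eqn:exc}, together with its augmentation to $S[t,y]/(v^{N_0})$. Dividing by $v^{N_0}$ does not change $M_\Sigma$. By excision, we may further invert the $y_j$ with $j\ne s$. The map $\psi_N$ is then induced by
\[
\cone\big(E(S')\to E(S'[y_s][v^{N_0}z_0,\dots,v^{N_0}z_l][1/h])\big)\to M_\Sigma(S'[y_s]/(v^{N_0})).
\]
In this form it extends the map $\psi_{N_0}$ for $S[v]$, and it commutes with the $\{y_j\}$ by Proposition \ref{prop:M}(2). The lemma now follows from Step 1.
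\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pro}]
For fixed $N$, the complex $M_N(S,P^n_m)$ is a finite sum of complexes $M_N(S,\{u\})$. So pro-surjectivity follows from Lemmas \ref{lem:weights} and \ref{lem:point}.

We prove pro-injectivity for every essentially smooth $S$, local or not, and every box whose factors are points or $P_m$. We use induction on the number of factors $P_m$. If there are none, the claim follows from Lemma \ref{lem:local} and the uniformity in Lemma \ref{lem:point}.

Now consider $P\times P_m$, with last variable $y$, and let $\alpha$ be in the kernel of $\psi$ at a large index. By induction for $(S[y],P)$, the image of $\alpha$ in the tower of $(S[y],P)$ dies at a smaller index. By Proposition \ref{prop:growth}, one step lower $\alpha$ comes from a class $\beta$ for the box $P\times\{1/m\}$. We have $\psi(\beta)=\psi(\alpha)=0$. By induction again, $\beta$ dies at a smaller index. Choosing these indices in the reverse order, we can make the last one any prescribed $N$.
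\end{proof}

\section{Comparison for a fixed modulus}\label{sec:fixed}

Lemma \ref{lem:weights} is a statement on homology, and the projection to $M_N(R,P^n_m)$ does not commute with the faces $y_i=1$. In this section, we first lift $\psi_N$ to a cubical map by a Rees construction. We then prove the theorems of the introduction.

\subsection{The regulator}\label{sec:regulator}
Let $N\ge m$. Call a pair $(r,s)$ of positive integers \emph{adapted to $N$} if $s/r>1/m$ and the interval $(1/m,s/r]$ contains no fraction with denominator $<N$. Such pairs exist, and they are also adapted to all smaller $N$.

Let $B_n=R[x_1,\dots,x_n,Y_1,\dots,Y_n]$. Let $G=\G_m^n$ act on $B_n[T]$, the $i$-th factor having weights $1,r,-s$ on $x_i,Y_i,T$ and fixing the other variables. The functions
\[
t=T(x_1\cdots x_n)^s,\qquad y_i=Y_i/x_i^r
\]
are invariant. Let $B^\bullet_n[T]$ be the cosimplicial ring of the action, with $B^\nu_n=B_n\otimes\sO(G^\nu)$, graded by the degree in $T$. Put
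\[
\tilde M_N(n)=\Tot M_N(B^\bullet_n[T]).
\]
This is a cubical object. The face $y_i=\epsilon$ sets $(x_i,Y_i)=(1,\epsilon)$ and omits the $i$-th factor of $G$. The $i$-th degeneracy sends $T$ to $Tx_i^s$. Setting all $x_i=1$ defines a cubical map $\tilde M_N(n)\to M_N(R[t,y])$.

If $a\ge1$ and $b\in aP^n_m$, then $t^ay^b=T^aY^b\prod_ix_i^{sa-rb_i}$ is divisible by every $x_i$. So each $h\in1+I_{N+1,l}(R,P^n_m)$ is an invariant element of $1+x_1\cdots x_nI_{N+1,l}(B_n)$. We pull back to the locus where the $x_i$ are invertible, extend by excision, and apply $\psi_N$. This gives a cubical map
\[
\tilde\psi_N:F_{N+1}(R,P^n_m)\to\Tot F_{N+1}(B^\bullet_n)\to\tilde M_N(n)
\]
which lifts $\psi_N$.

\begin{lem}\label{lem:Rees}
\begin{enumerate}
\item The map $\tilde M_N(n)\to M_N(R[t,y])$ is an equivalence onto the summand $M_N(R,P^n_m)$.
\item The maps $|\tilde M_N(\bullet)|\to|\tilde M_m(\bullet)|\leftarrow M_m(R[t])$ are equivalences.
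\end{enumerate}
\end{lem}

\begin{proof}
By Proposition \ref{prop:M}(1), it suffices to prove the corresponding statements for $L\Omega^j$ in each $T$-degree $a$ with $0<a<N$. The complexes $L\Omega^j_R$ are bounded. So the K\"unneth formula reduces us to ordinary forms and $R=\Z$.

(1) The cosimplicial group $\Omega^j_{B^\bullet_n[T]}$ is graded by the exponents $(a,b,e)$ of $(T,Y,x)$, with $\sO(G)$ in degree zero. As $G$ is commutative, the action of its universal point on the action groupoid is isomorphic to the identity. So $G$ acts trivially on the cohomology, and only the components with $e_i=sa-rb_i$ for all $i$ contribute.

Since $(r,s)$ is adapted, no such $e_i$ is zero. If some $e_i<0$, the component vanishes. If all $e_i>0$, which means $b\in aP^n_m$, the component is unchanged by inverting the $x_i$. After inverting them, the $G$-scheme is $G\times\Spec\Z[t,y]$. Its action groupoid is equivalent to the slice $x=1$. So the cohomology of the component is $(\Omega^j_{\Z[t,y]})_{(a,b)}$, placed in degree zero.

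(2) By (1), we must study the cubical group of $j$-forms on $\Z[t,y_1,\dots,y_n]$ of weight $a$ in $t$ and weight $\le a/m$ in each $y_i$. For $a<m$, it is constant. For $a\ge m$, multiplication by a new first cube coordinate preserves it and contracts its nondegenerate complex.
\end{proof}

Taking $N=m$, we define
\[
\phi:C_m(R)\to|F_{m+1}(R,P^\bullet_m)|\xrightarrow{\tilde\psi_m}|\tilde M_m(\bullet)|\simeq M_m(R[t]).
\]
It is natural in $R$.

The substitutions $x_i\mapsto x_i^d$ and $T\mapsto T(x_1\cdots x_n)^e$ map the construction for $(r,s)$ to those for $(dr,ds)$ and $(r,s+e)$. They preserve $t$, $y$ and the slice $x=1$. Any two adapted pairs map in this way to a third one. So $\phi$ is independent of $(r,s)$ up to homotopy. The same substitutions compare different moduli, and show that $\phi$ commutes with restriction. The substitution $T\mapsto T^d$, from $(r,ds)$ to $(r,s)$, shows that it commutes with the Verschiebung $t\mapsto t^d$. All these substitutions are determined by their effect on $t$, the $y_i$ and the $x_i$, so any finite number of these compatibilities can be realized simultaneously.

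\begin{prop}\label{prop:fixed}
If $k$ and $R$ are local, then $\phi$ is an equivalence.
\end{prop}

\begin{proof}
It suffices to check this with coefficients in each prime field $\Lambda$. For $N\ge m$, the map
\[
C_m(R)\to|F_{N+1}(R,P^\bullet_m)|
\]
is an equivalence. Indeed, fix $l$ and consider the substitution $(z_1,\dots,z_l)\mapsto(\lambda z_1,\dots,\lambda z_l)$, with $\lambda$ a new first cube coordinate. A monomial of $t$-degree $a$ acquires $\lambda$-degree at most $a/m$. This gives a homotopy which shows that $C_m(R)\to|F_{N+1,l}(R,P^\bullet_m)|$ is an equivalence for every $l$.

Fix $N'$ and a pair adapted to it. For $m\le N\le N'$, let $Q_N(n)$ be the cone of $\tilde\psi_N$. By the above and Lemma \ref{lem:Rees}(2), every $|Q_N(\bullet)|$ is equivalent to $\cone(\phi)$, and the transition maps between them are equivalences. Each $Q_N(n)$ is connective by (M2) and Proposition \ref{prop:M}(1).

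By Lemma \ref{lem:Rees}(1), $H_iQ_N(n)$ is an extension of a kernel by a cokernel of the maps of Theorem \ref{thm:pro}. So, given $i,n,N$, there is $N_1$ such that $H_iQ_{N_1}(n)\to H_iQ_N(n)$ is zero whenever $N'\ge N_1$. The index $N_1$ does not depend on the adapted pair.

Now fix a degree $d\ge0$. The group $H_d|Q_N(\bullet)|$ has a natural filtration of length $d+1$ whose graded pieces are subquotients of the $H_{d-n}Q_N(n)$, for $0\le n\le d$. For $N'$ large, the transition map from $N'$ to $m$ is a composite of $d+1$ maps that vanish on all of these pieces. So it is zero on $H_d$. As it is also an isomorphism, $H_d\cone(\phi)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eqn:grTR}, we must show that
\[
\phi\circ{\rm cl}:z^q(R|m,\bullet)[1]\to M^q_m(R[t])
\]
is an equivalence for $m\ge2$. Both sides are Zariski sheaves whose stalks are their values on the local rings, by Lemma \ref{lem:Zariski} and Proposition \ref{prop:M}(1). As $R$ is noetherian of finite dimension, we may assume that $R$ and $k$ are local. If the residue field of $k$ is infinite, we conclude by Theorem \ref{thm:moving} and Proposition \ref{prop:fixed}. So the theorem holds for every base with infinite residue fields.

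Suppose that the residue field is finite. Fix a prime field $\Lambda$ of coefficients, and a prime $\ell$ which is invertible in $k$ and in $\Lambda$. Let $\sO_\infty=\bigcup_\nu\sO_\nu$ be the ring of integers of the cyclotomic $\Z_\ell$-extension of $\Q$. Then $k\otimes\sO_\infty$ is a finite product of fields or semi-local Dedekind domains with infinite residue fields. So the theorem holds for $R\otimes\sO_\infty$. Both sides commute with the union over $\nu$. Each $R\otimes\sO_\nu$ is a Galois \'etale extension of $R$ of degree invertible in $\Lambda$, and both cycles and the $L\Omega^j$ satisfy Galois descent. Taking Galois invariants on homology proves the theorem for $R$.

The compatibilities were shown in \S\ref{sec:regulator}. The spectral sequence is that of the motivic filtration. It converges strongly because the $i$-th step is $i$-connective.
\end{proof}

\subsection{Applications}

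\begin{proof}[Proof of Theorem \ref{thm:integers}]
For $j\ge1$, the complex $L\Omega^j_{\sO_K}$ is concentrated in degree $j-1$. For $i\ge1$, the pieces $L\Omega^j\otimes T_{i-j}[2i-j]$ of $\gr^i\THH(\sO_K)$ therefore lie in degrees $2i-2$ and $2i-1$. A differential of the spectral sequence raises $i$ and lowers the degree, so all differentials vanish. By \cite{LM}, $\THH_{2i-1}(\sO_K)\simeq\mathfrak D^{-1}/i\sO_K$, and the groups of positive even degree are zero. Also $\THH_0$ is accounted for by $\gr^0$. So $\gr^i\THH(\sO_K)=\THH_{2i-1}(\sO_K)[2i-1]$, and we apply Theorem \ref{thm:main} with $k=R=\sO_K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prism}]
The first formula follows from Theorem \ref{thm:main} and the equivalence $\gr^q\THH(R)^\wedge_p\simeq\sN^q\Prism_R[2q]$ of \cite{BMS}.

For $r\ge2$, the quotient $z^q(R|r,\bullet)/z^q(R|r+1,\bullet)$ is the fibre of $M^q_{r+1}(R[t])\to M^q_r(R[t])$. By \eqref{eqn:grd}, its $p$-completion is the weight $r$ part of $(\Prism_{R[t]}\{q\}/\sN^{\ge q})[2q-1]$. By \S\ref{sec:regulator}, these identifications commute with $t\mapsto t^p$. So the completed colimit over $r=p^\nu$ is the weight one part of the same complex for $R[t^{1/p^\infty}]$. The weight one part of $\THH(R[t^{1/p^\infty}])$ is $\THH(R)\otimes(\colim_\nu S^1/C_{p^\nu})_+$, and the space $\colim_\nu S^1/C_{p^\nu}$ is $p$-adically a point. This identifies that part with $\THH(R)$ after $p$-completion, equivariantly and naturally in $R$. Quasisyntomic descent in $R$ now gives the second formula.
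\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K}]
We have $\TCH^q(R,n;m)=H_nM^q_{m+1}(R[t])$. By Proposition \ref{prop:M}(3), the towers $M^q_N(R[t])$ and $\bar E^q(R[t]/(t^N))$ are pro-equivalent. This gives the first assertion of (1). The relative $K$-theory of $R[t]/(t^N)$ agrees with its relative $\TC$ by \cite{DGM}. Thus it has a filtered map to $\TR^{[N-1]}(R)[1]$, which is the above pro-equivalence on graded pieces. Only the pieces with $q\le n+1$ affect $\pi_n$, so the second assertion follows.

Part (2) and the vanishing in (3) follow from Proposition \ref{prop:M}(1), since the $L\Omega^j$ satisfy \'etale descent. The proof of that proposition also shows that $M^q_{m+1}(R[t])\otimes\Q$ is an extension of the complexes $(\Omega^{<q}_{R[t]\otimes\Q})_r[2q-1]$ for $1\le r\le m$. The de Rham complex is exact in weight $r$, so each of these is $\Omega^{q-1}_{R\otimes\Q}[q]$. This completes the proof.
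\end{proof}

\end{document}
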